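\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\def\BZ{\mathbb Z}
\def\BQ{\mathbb Q}
\def\BV{\mathbb V}
\def\calA{\mathcal A}
\def\calB{\mathcal B}
\def\calC{\mathcal C}
\def\calM{\mathcal M}
\def\calO{\mathcal O}
\def\calS{\mathcal S}
\def\gl{\mathfrak{gl}}
\def\fg{\mathfrak g}
\def\fn{\mathfrak n}
\def\bl{\boldsymbol\lambda}
\def\ep{\epsilon}
\def\tr{\operatorname{tr}}
\def\Hom{\operatorname{Hom}}
\def\End{\operatorname{End}}
\def\ac{\operatorname{ac}}
\def\tp{\mathrm{top}}
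\def\id{\mathrm{id}}
\numberwithin{equation}{section}

\begin{document}

\title[The crossing number of a satellite]{The crossing number of a satellite
and the degree of its quantum invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Freedman--He conjecture predicts that a satellite of a knot $K$ with winding
number $\omega$ has at least $\omega^2c(K)$ crossings. We prove this, for every
pattern, when $K$ is an alternating knot, an adequate knot, a torus knot, or any
connected sum of such knots. We also prove that the crossing number is additive
for these sums, including the sum of a torus knot and an alternating knot.
For an arbitrary companion we give a lower bound in terms of the degree of its
colored $\gl_N$ invariants.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\label{sec.intro}

In their work on the energy of divergence-free fields, Freedman--He \cite{FH}
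introduced the asymptotic crossing number of a knot. We use it in the form
\begin{equation}
\label{eq.ac}
\ac(K)=\inf_S \frac{c(S)}{\omega(S)^2},
\end{equation}
where $c$ is the crossing number and $S$ runs over the satellites of $K$ with
winding number $\omega(S)\geq1$. Clearly $\ac(K)\leq c(K)$. Two long-standing
conjectures assert that
\begin{itemize}
\item $\ac(K)=c(K)$ for every knot \cite[Problem 1.68]{Ki},
\item $c(K_1\#K_2)=c(K_1)+c(K_2)$ for every pair of knots
\cite[Problem 1.65]{Ki}.
\end{itemize}
We know of no nontrivial knot for which the first has been proved. For the
trefoil, the bound of \cite{FH} is $\ac\geq1$, while $c=3$.

The degree of the colored Jones polynomial bounds the crossing number from
below, and the colored Jones polynomial of a satellite is a sum of the form
\[
J_{S,n}(q)=\sum_m a_{n,m}(q)\,J_{K,m}(q).
\]
The difficulty is cancellation. For the untwisted Whitehead double of the
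unknot, for instance, some summands have degree quadratic in $n$, whereas the
sum has degree linear in $n$. For this reason the method has been applied to
special patterns only.

Our approach has a parallel in Garoufalidis's study of the 3D index \cite{Ga}. There
a $q$-series is examined together with all of its shifts. Along a ray of the
lattice, the quadratic part of the degree does not depend on the shift, and the
recursion relations among the shifts single out a module of rank one. Here the
ray is the ray of colors, and the shifts come from adding a graph with fixed
colors to the complement of $S$. The resulting sequences form a module, all of
whose elements obey the quadratic bound given by a diagram of $S$. We show that
this module contains the \emph{single} term $J_{K,\omega n}$, so no cancellation
has to be analyzed. Our aims are to
\begin{itemize}
\item[(a)] prove both conjectures for connected sums of adequate knots and torus
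knots; see Theorem \ref{thm.1};
\item[(b)] bound the crossing number of a satellite of an arbitrary knot; see
Theorem \ref{thm.2};
\item[(c)] show that the contribution of the highest weight vectors to the
invariant of a closed braid is a fixed linear combination of invariants of
decorated links; see Theorem \ref{thm.4}.
\end{itemize}
Both conjectures remain open for general knots, and our bounds are empty when
the winding number is zero.

\section{Crossing numbers, satellites and degrees}
\label{sec.results}

\subsection{Crossing numbers}

Knots are oriented and lie in $S^3$. A \emph{satellite} of $K$ is a knot $S$ in
the interior of a tubular neighborhood of $K$; we allow $S=K$. Its
\emph{winding number} $\omega$ is its class in the first homology of that
neighborhood. We orient $S$ so that $\omega\geq0$. For a diagram $D$, let
$c_+(D)$ and $c_-(D)$ be the numbers of positive and negative crossings.

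Every alternating knot is \emph{adequate}; see \cite[Chapter 5]{Li} for the
definition. A knot is \emph{twist positive} if it is the closure of a braid
$\Delta^2\beta'$, where $\Delta^2$ is the positive full twist and $\beta'$ is a
positive braid. Examples are the positive torus knots and the Lorenz knots
\cite{BW}.

\begin{theorem}
\label{thm.1}
Let $K=K_1\#\cdots\#K_r$, where each $K_i$ is adequate, twist positive, or the
mirror image of a twist positive knot. Every satellite $S$ of $K$ with winding
number $\omega$ satisfies
\[
c(S)\geq\omega^2\bigl(c(K_1)+\dots+c(K_r)\bigr).
\]
\end{theorem}

Taking $S=K$, and using $c(K)\le\sum_i c(K_i)$, we obtain the following.

\begin{corollary}
\label{cor.1}
For $K$ as in Theorem \ref{thm.1},
\[
\ac(K)=c(K)=c(K_1)+\dots+c(K_r).
\]
In particular, the Freedman--He conjecture holds for all alternating knots and
all torus knots.
\end{corollary}

\begin{remark}
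For each $\omega\geq1$, the blackboard parallel of a minimal diagram can be
joined into a knot with $\omega^2c(K)+\omega-1$ crossings. So Theorem
\ref{thm.1} determines the least crossing number of a satellite of winding
number $\omega$ with an error of at most $\omega-1$.
\end{remark}

\subsection{The degree of the colored invariants}

Let $J^N_{K,n}(q)$ be the $U_q(\gl_N)$ invariant of the zero-framed knot $K$,
colored by the $n$th symmetric power of the vector representation. Conventions
are in Section \ref{sub.conv}. We have $J^1_{K,n}=1$, and $J^2_{K,n}$ is the
unreduced colored Jones polynomial in the variable $t=q^{-2}$. For
$f\in\BQ(q)$, let $\delta_-(f)$ be the order of its zero at $0$ and $\delta_+(f)$
the order of its pole at $\infty$. For a Laurent polynomial these are the lowest
and the highest exponent.

\begin{theorem}
\label{thm.2}
Let $K_1,\dots,K_r$ be arbitrary knots, let $N_1,\dots,N_r\geq1$, and put
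$F_n=\prod_iJ^{N_i}_{K_i,n}$. If $D$ is a diagram of a satellite of
$K_1\#\cdots\#K_r$ with winding number $\omega\geq1$, then
\[
\delta_-(F_n)\geq-\frac{c_+(D)}{\omega^2}\,n^2-O(n),\qquad
\delta_+(F_n)\leq\frac{c_-(D)}{\omega^2}\,n^2+O(n).
\]
\end{theorem}

For $r=1$ and $N_1=2$, this says that $\ac(K)$ is at least half the Jones
diameter of $K$, in the sense of \cite{KL}, for every knot. The next proposition
supplies the knots for which the bounds are attained.

\begin{proposition}
\label{prop.sharp}
Each knot $K_i$ allowed in Theorem \ref{thm.1} has a diagram $D_i$ and ranks
$N_i^+,N_i^-\geq1$ such that
\[
\delta_-\bigl(J^{N_i^+}_{K_i,n}\bigr)=-c_+(D_i)n^2+O(n),\qquad
\delta_+\bigl(J^{N_i^-}_{K_i,n}\bigr)=c_-(D_i)n^2+O(n).
\]
\end{proposition}

\begin{proof}(of Theorem \ref{thm.1})
We may assume $\omega\geq1$. Apply Theorem \ref{thm.2} once with the ranks
$N_i^+$ and once with the ranks $N_i^-$. Every diagram $D$ of $S$ then satisfies
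\begin{equation}
\label{eq.signed}
c_\pm(D)\geq\omega^2\sum_ic_\pm(D_i).
\end{equation}
Add the two inequalities.
\end{proof}

\begin{remark}
By \eqref{eq.signed} with $S=K$, all minimal diagrams of a knot in Theorem
\ref{thm.1} have the same writhe. This fails for the Perko knot, so the argument
cannot apply to all knots.
\end{remark}

\subsection{Earlier work}

For arbitrary knots, Freedman--He \cite{FH} proved $\ac(K)\geq2g(K)-1$, where
$g$ is the genus. They also work with a two-component variant of \eqref{eq.ac},
in which only the crossings between the components are counted; we make no claim
about that variant. Lackenby proved $c(S)\geq10^{-13}c(K)$ for all satellites
\cite{La2}, and $c(K_1\#\cdots\#K_r)\geq\frac1{152}\sum_ic(K_i)$ \cite{La1}.

For adequate companions, a preprint of Jim\'enez Pascual \cite{JP} treats the
inequality $c(S)\geq c(K)$. Sharper results, several of them exact, are known
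for particular patterns: Whitehead doubles \cite{KL}, Mazur doubles \cite{BMT}
and cables \cite{KM}. They rest on explicit degree computations such as those of
\cite{KT}. In particular, Theorem \ref{thm.1} was known for cables of adequate
knots, in a slightly stronger form \cite{KM}.

The crossing number is additive for adequate knots \cite{Th}, and for a class
containing the torus knots, by Diao \cite{Di} and Gruber \cite{Gr}. The two
proofs use different inequalities. As far as we know, additivity for the sum of
a torus knot and an arbitrary alternating knot was open. The crossing number of
a single twist positive knot is known \cite{FW,Mu}. Degrees of colored
invariants in higher rank are studied in \cite{GV,Ve}.

\begin{question}
Does Theorem \ref{thm.1} remain true with the wrapping number in place of the
winding number?
\end{question}

\section{The module of a knot}
\label{sec.module}

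\subsection{Conventions}
\label{sub.conv}

Let $\Bbbk=\BQ(q)$, and let $\calC_N$ be the ribbon category of
finite-dimensional type~1 modules of $U_q(\gl_N)$ over $\Bbbk$. Its simple
objects $V_\lambda$ are indexed by the dominant weights
$\lambda=(\lambda_1\geq\dots\geq\lambda_N)\in\BZ^N$. Write $\ep_a$ for the
standard basis of $\BZ^N$, and put
\[
W=V_{\ep_1},\qquad \rho=\tfrac12(N-1,N-3,\dots,1-N),\qquad
C(\lambda)=(\lambda,\lambda+2\rho).
\]
The operator $q^\xi$ acts on the weight space $\mu$ by $q^{(\xi,\mu)}$. The
Reshetikhin--Turaev invariant of a colored ribbon graph $G$ is $\langle G\rangle$.
We use the following standard facts; see \cite{Lu,Tu} for (R1)--(R3) and
\cite[Chapter 2]{NT} for (R4).

\begin{itemize}
\item[(R1)] The braiding $\check R$ is the flip composed with
$q^{\sum_aE_{aa}\otimes E_{aa}}\sum_{\gamma\geq0}\Theta_\gamma$. Here
$\Theta_0=1$, and $\Theta_\gamma$ raises the weight of the first factor by
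$\gamma$ and lowers that of the second by $\gamma$. The terms with $\gamma$ in the
root lattice of a standard Levi subalgebra give the braiding of that subalgebra.
\item[(R2)] The twist of $V_\lambda$ is $q^{C(\lambda)}$. Hence the full twist on
$\bigotimes_iV_{\lambda^i}$ acts on the $V_\nu$-isotypic component by
$q^{C(\nu)-\sum_iC(\lambda^i)}$. The blackboard-framed closure of a braid with
operator $B$ has invariant $\tr(q^{2\rho}B)$.
\item[(R3)] A positively linked meridian colored by $V_\nu$ acts on a strand
colored by $V_\mu$ as the scalar $s_\nu(q^{2(\mu+\rho)})$, where $s_\nu$ is the
Schur function.
\item[(R4)] For real $q>0$, the objects carry inner products, algebraic in $q$
and compatible with tensor products, such that isotypic decompositions are
orthogonal, $\check R_{V,V'}^*=\check R_{V',V}$, and the cups and caps of
$V_\lambda$ have norm $(\dim_qV_\lambda)^{1/2}$.
\end{itemize}

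\subsection{Decorations}

A \emph{decoration} of a link is a $\calC_N$-colored ribbon graph in its
complement, possibly with coupons. Its colors and coupons stay fixed when the
colors of the link vary. Let $K_{(n)}$ be the zero-framed knot $K$ colored by
$V_{n\ep_1}$, so that $J^N_{K,n}=\langle K_{(n)}\rangle$.

We identify two sequences in $\Bbbk$ if they agree for large $n$. The field
$\Bbbk(x)$ acts on such sequences by $x=q^n$.

\begin{definition}
The \emph{module} $\calM_N(K)$ is the $\Bbbk(x)$-span of the sequences
$n\mapsto\langle K_{(n)}\cup\Gamma\rangle$, where $\Gamma$ runs over the
decorations of $K$.
\end{definition}

\begin{theorem}
\label{thm.3}
\begin{itemize}
\item[(a)] If $D$ is a diagram of $K$ and $f\in\calM_N(K)$, then
\[
\delta_-(f_n)\geq-c_+(D)n^2-O(n),\qquad \delta_+(f_n)\leq c_-(D)n^2+O(n).
\]
\item[(b)] If $1\leq N'\leq N$, then $J^{N'}_K\in\calM_N(K)$.
\item[(c)] If $f\in\calM_N(K_1)$ and $f'\in\calM_N(K_2)$, then
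$ff'\in\calM_N(K_1\#K_2)$.
\item[(d)] Let $S$ be a satellite of $K$ with winding number $\omega\geq1$, and
let $j\in\BZ$. If $f\in\calM_N(K)$, then $n\mapsto f_{\omega n+j}$ belongs to
$\calM_N(S)$.
\end{itemize}
\end{theorem}

Part (a) is proved in Section \ref{sec.degree}, and the other parts in Section
\ref{sec.operations}.

\begin{proof}(of Theorem \ref{thm.2})
Let $N=\max_iN_i$. By (b) and (c), $F\in\calM_N(K_1\#\cdots\#K_r)$. By (d), each
of the sequences $n\mapsto F_{\omega n+j}$, for $0\leq j<\omega$, lies in the
module of the satellite. Apply (a) to each of them.
\end{proof}

\section{The degree along the ray of colors}
\label{sec.degree}

\subsection{A single crossing}

For $N\geq2$, the module $V_{n\ep_1}\otimes V_{n\ep_1}$ is the sum of the modules
$V_{(2n-j)\ep_1+j\ep_2}$ for $0\leq j\leq n$. For $N=1$ only $j=0$ occurs. By
(R2), $\check R$ acts on the $j$th summand by
\begin{equation}
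\label{eq.eigen}
\pm q^{(n-j)^2-j},\qquad\text{where}\quad -n\leq(n-j)^2-j\leq n^2 .
\end{equation}
Since $C(n\ep_1)=n^2+(N-1)n$, the eigenvalues of the zero-framed crossing
$q^{-C(n\ep_1)}\check R$ have the form
\begin{equation}
\label{eq.range}
\pm q^e,\qquad -n^2-Nn\leq e\leq0 .
\end{equation}

\subsection{Proof of part (a) of Theorem \ref{thm.3}}

For $0\neq r\in\Bbbk(x)$ we have $\delta_\pm(r(q^n))=O(n)$. So it suffices to
treat $f_n=\langle K_{(n)}\cup\Gamma\rangle$.

Isotope $K$ to a position that projects to $D$, carrying $\Gamma$ along. Put the
resulting diagram in Morse position, with both strands pointing upward at each
crossing of $D$. Then $f_n$ is a composition of a fixed number of elementary
maps tensored with identities. We absorb the framing correction into the
crossings of $D$.

Let $q$ be real, and either small or large, and put $Q=\max\{q,q^{-1}\}$. We
estimate norms using (R4), up to constants that may depend on $n$ but not on $q$.
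\begin{itemize}
\item A cup or a cap has norm at most $Q^{O(n)}$.
\item A coupon, or a crossing of $\Gamma$ with itself, has norm at most $Q^{O(1)}$.
\item A crossing between $K$ and $\Gamma$ has norm at most $Q^{O(n)}$. Indeed,
let $V_\lambda$ be $V_{n\ep_1}$ or its dual, and let $V_\mu$ be fixed. The squared
singular values of $\check R$ are $q^{C(\nu)-C(\lambda)-C(\mu)}$, where
$\nu-\lambda$ is a weight of $V_\mu$. These exponents are $O(n)$.
\item By \eqref{eq.range}, for $q<1$ a positive crossing of $D$ has norm at most
$Q^{n^2+Nn}$ and a negative crossing has norm at most $1$. For $q>1$ the two
bounds are exchanged.
\end{itemize}
Thus, up to a constant, $|f_n(q)|\leq Q^{c_+(D)n^2+O(n)}$ as $q\to0$, and
$|f_n(q)|\leq Q^{c_-(D)n^2+O(n)}$ as $q\to\infty$. These are the required bounds.
\qed

\subsection{Proof of Proposition \ref{prop.sharp}}

For an adequate diagram take $N_i^\pm=2$. The statement is then the known
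formula for the degree of the colored Jones polynomial of an adequate knot
\cite{FKP}.

Taking the mirror image replaces $q$ by $q^{-1}$ and exchanges $c_+$ and $c_-$.
So it remains to consider the closure $K$ of a braid $\Delta^2\beta'$ on $N\geq2$
strands, written as a positive word of length $\ell$. As $c_-=0$, the rank
$N_i^-=1$ will do. We take $N_i^+=N$, and argue as in the computation of
Rosso--Jones for torus knots \cite{RJ}.

Write $V_{n\ep_1}^{\otimes N}=\bigoplus_\nu V_\nu\otimes H_\nu$. By (R2), the
blackboard-framed invariant is
\begin{equation}
\label{eq.twist}
\sum_\nu\dim_q(V_\nu)\,q^{C(\nu)-NC(n\ep_1)}\,\tr(\beta'|H_\nu).
\end{equation}
Let $\nu_0=(n,\dots,n)$. By the Pieri rule $\dim H_{\nu_0}=1$, so all the braid
generators act on $H_{\nu_0}$ by the same scalar. Since
$C(\nu_0)-NC(n\ep_1)=-N(N-1)n$ and $\Delta^2$ has length $N(N-1)$, this scalar is
$\pm q^{-n}$. Also $\dim_qV_{\nu_0}=1$. So the term $\nu_0$ of \eqref{eq.twist}
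is $\pm q^{-\ell n}$.

Every other weight has the form $\nu=\nu_0+\mu$, with $\mu\neq0$ dominant and
$\sum_a\mu_a=0$. Then
\[
C(\nu)-C(\nu_0)=(\mu,\mu)+(\mu,2\rho),\qquad
\delta_-(\dim_qV_\nu)=-(\mu,2\rho).
\]
For $0<q<1$, each generator has norm at most $q^{-n}$, by \eqref{eq.eigen} and
(R4). Hence $\delta_-(\tr(\beta'|H_\nu))\geq-(\ell-N(N-1))n$. The term $\nu$
therefore has $\delta_-\geq-\ell n+(\mu,\mu)>-\ell n$.

So \eqref{eq.twist} has $\delta_-=-\ell n$. Multiplying by the framing correction
$q^{-\ell C(n\ep_1)}$ gives $\delta_-(J^N_{K,n})=-\ell n^2-\ell Nn$.
\qed

\section{Reduction to highest weights}
\label{sec.reduction}

\subsection{The statement}

Fix a dominant weight $\xi$. The \emph{$\xi$-degree} of a vector or an operator of
weight $\mu$ is $(\mu,\xi)$. For a tuple $\bl=(\lambda^1,\dots,\lambda^k)$ of
dominant weights, put $V_{\bl}=\bigotimes_iV_{\lambda^i}$. The largest
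$\xi$-degree in $V_{\bl}$ is $h=\sum_i(\lambda^i,\xi)$. Let $V_{\bl}^{\tp}$ be the
subspace of that degree.

Let $\beta$ be a braid on $k$ strands. If $\bl$ is a coloring of its closure,
write $\hat\beta_{\bl}$ for the colored closure with the blackboard framing, and
$B$ for the operator of $\beta$ on $V_{\bl}$. It preserves $V_{\bl}^{\tp}$.

\begin{theorem}
\label{thm.4}
There are decorations $\Gamma_1,\dots,\Gamma_t$ of $\hat\beta$, and Laurent
polynomials $r_1,\dots,r_t,p$ over $\Bbbk$ in the variables $q^{2\lambda^i_a}$,
such that every coloring $\bl$ of $\hat\beta$ satisfies $p(\bl)\neq0$ and
\begin{equation}
\label{eq.reduction}
\sum_{\alpha=1}^t r_\alpha(\bl)\,\langle\hat\beta_{\bl}\cup\Gamma_\alpha\rangle
=p(\bl)\,\tr\bigl(q^{2\rho}B\,\big|\,V_{\bl}^{\tp}\bigr).
\end{equation}
\end{theorem}

The essential point is that the decorations do not depend on $\bl$. The proof
applies the Hopf trace formula to a $q$-analogue of the complex that computes Lie
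algebra cohomology. It is modeled on the classical expression of characters
through the cohomology of a nilpotent radical \cite{Ko,HS}.

\subsection{The monodromy algebra}

Add a strand colored by $W$ to the left of $k$ vertical strands. For
$1\leq i\leq k$, let $L_i$ be the standard pure braid in which the new strand
goes once, positively, around the $i$th strand and passes behind those in
between. We view $L_i$ as an $N\times N$ matrix with entries $L_{i,ab}$ in the
algebra $\prod_{\bl}\End(V_{\bl})$, where the product is over all $k$-tuples of
dominant weights. The entry $L_{i,ab}$ has weight $\ep_b-\ep_a$.

Let $Z_i$ be the central element that acts on $V_{\bl}$ by
$q^{2\sum_a\lambda^i_a}$. Let $\calA$ be the $\Bbbk$-algebra generated by the
$L_{i,ab}$ and the $Z_i^{\pm1}$. This is a realization of the reflection equation
algebra of a punctured disk \cite{Al,Ma}. It is graded by weights. Let
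$I\subset\calA$ be the left ideal generated by all the homogeneous elements of
positive $\xi$-degree.

Each $V_{\bl}$ is an $\calA$-module. For a graded free module $F$, we say that
$f\in\Hom_\calA(F,V_{\bl})$ has weight $\mu$ if it raises weights by $\mu$.

\begin{proposition}
\label{prop.res}
\begin{itemize}
\item[(a)] Conjugation by the operator of a braid is an automorphism of $\calA$.
\item[(b)] There is a finite graded resolution
\[
0\to F_d\to\dots\to F_1\to F_0=\calA\to\calA/I\to0
\]
by finitely generated free modules. For $j\geq1$, the module $F_j$ has a
homogeneous basis whose elements have positive $\xi$-degree.
\item[(c)] If the complex $\Hom_\calA(F_\bullet,V_{\bl})$ has nonzero cohomology
in weight $\mu$, then there are permutations $w_1,\dots,w_k\in S_N$ such that
\begin{equation}
\label{eq.kostant}
(\mu,\xi)=\sum_i\bigl(w_i(\lambda^i+\rho)-\rho,\ \xi\bigr).
\end{equation}
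\end{itemize}
\end{proposition}

The proof is in Appendix \ref{sec.app}. The next lemma converts traces into
decorations.

\begin{lemma}
\label{lem.dec}
Let $u$ be a product of some of the operators $L_{i,ab}$ and $q^{2\xi}$. There is
a decoration $\Gamma$ of $\hat\beta$ such that
$\tr(q^{2\rho}uB)=\langle\hat\beta_{\bl}\cup\Gamma\rangle$ for all colorings $\bl$.
\end{lemma}

\begin{proof}
The operator $q^{2\xi}$ is a matrix entry of a braid, just as $L_{i,ab}$ is. To
see this, let a strand colored by $V_\xi$ go around all $k$ strands from the
left. By (R1), the diagonal entry at its highest weight vector is $q^{2\xi}$.

Bend the lower end of the auxiliary strand up on the left. This writes each
factor of $u$ as $(\eta\otimes\id)\circ G$. Here
$G\colon V_{\bl}\to Y\otimes V_{\bl}$ is the operator of a tangle made of $k$
vertical strands and auxiliary arcs, and $\eta\in Y^*$. The tangle, the object
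$Y$ and the functional $\eta$ do not depend on $\bl$. By stacking tangles, we see
that $u$ itself has this form.

Closing the $k$ strands of $GB$ on the right gives a morphism $\Bbbk\to Y$, that
is, an invariant vector of $Y$. The value of $\eta$ on this vector is
$\tr(q^{2\rho}uB)$. This value is unchanged if we compose $\eta$ with the
equivariant projection onto the invariants. Then $\eta$ is a morphism of
$\calC_N$, and we use it as a coupon.
\end{proof}

\subsection{Proof of Theorem \ref{thm.4}}

Let $\phi(a)=B^{-1}aB$. This automorphism of $\calA$ preserves weights, so it
preserves $I$ and acts on $\calA/I$. By the comparison theorem for free
resolutions, that action lifts to a weight-preserving chain map
\[
\Phi\colon F_\bullet\to F_\bullet,\qquad \Phi(am)=\phi(a)\Phi(m),\qquad
\Phi|_{F_0}=\phi .
\]
Let $(e_\alpha)$ be the union of the homogeneous bases of the $F_j$. Let
$j_\alpha$ be the homological degree of $e_\alpha$ and $\gamma_\alpha$ its
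weight. Write $\Phi(e_\alpha)=\sum_{\alpha'}\Phi_{\alpha\alpha'}e_{\alpha'}$. The
elements $\Phi_{\alpha\alpha}\in\calA$ have weight zero. None of these data
depends on a coloring.

Now fix a coloring $\bl$, and put $C^j=\Hom_\calA(F_j,V_{\bl})$. The formula
$Tf=B\circ f\circ\Phi$ defines a weight-preserving endomorphism of the complex
$C^\bullet$, because $B\phi(a)=aB$. The weight space $C^j_\mu$ is the sum of the
weight spaces $(V_{\bl})_{\mu+\gamma_\alpha}$ over the $\alpha$ with
$j_\alpha=j$. So the Lefschetz number of $T$ in weight $\mu$ is
\begin{equation}
\label{eq.lef}
\Lambda_\mu=\sum_\alpha(-1)^{j_\alpha}
\tr\bigl(B\Phi_{\alpha\alpha}\,\big|\,(V_{\bl})_{\mu+\gamma_\alpha}\bigr).
\end{equation}
We need two properties of these numbers.

First, suppose that $(\mu,\xi)=h$. For $j_\alpha\geq1$, the weight
$\mu+\gamma_\alpha$ has $\xi$-degree greater than $h$, so it does not occur in
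$V_{\bl}$. Hence $\Lambda_\mu=\tr(B|(V_{\bl})_\mu)$.

Second, by the Hopf trace formula, $\Lambda_\mu=0$ unless \eqref{eq.kostant}
holds for some tuple $w=(w_1,\dots,w_k)$. Let $h_w$ be the right hand side of
\eqref{eq.kostant}. If every $w_i$ fixes $\xi$, then $h_w=h$. Otherwise $h_w<h$,
since each $\lambda^i+\rho$ is strictly dominant.

Define
\[
g(z)=\prod_w\bigl(z-q^{2h_w}\bigr),\qquad p(\bl)=g(q^{2h}),
\]
where $w$ runs over the tuples in which some $w_i$ does not fix $\xi$. Then
$p(\bl)\neq0$. Both $p$ and the coefficients of $g$ are fixed Laurent polynomials
in the $q^{2\lambda^i_a}$. The two properties give
\[
\sum_\mu q^{(2\rho,\mu)}g\bigl(q^{2(\mu,\xi)}\bigr)\Lambda_\mu
=p(\bl)\,\tr\bigl(q^{2\rho}B\,\big|\,V^{\tp}_{\bl}\bigr).
\]
By \eqref{eq.lef}, the left hand side equals
\[
\sum_\alpha(-1)^{j_\alpha}q^{-(2\rho,\gamma_\alpha)}
\tr\Bigl(q^{2\rho}\,g\bigl(q^{-2(\gamma_\alpha,\xi)}q^{2\xi}\bigr)\,
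\Phi_{\alpha\alpha}B\,\Big|\,V_{\bl}\Bigr).
\]
Expand $g$ in powers of its argument, and expand $\Phi_{\alpha\alpha}$ in the
generators of $\calA$. The $Z_i^{\pm1}$ act by monomials in the
$q^{2\lambda^i_a}$. Lemma \ref{lem.dec} now puts this sum in the form of the left
hand side of \eqref{eq.reduction}.
\qed

\section{Change of rank, connected sums and satellites}
\label{sec.operations}

\subsection{Proof of part (b) of Theorem \ref{thm.3}}

Present $K$ as a closed braid on $k$ strands. Apply Theorem \ref{thm.4} with
$\xi=\ep_1+\dots+\ep_{N'}$ and all colors equal to $n\ep_1$. Then $r_\alpha$ and
$p$ become Laurent polynomials in $x=q^n$, with $p\neq0$.

The space $V^{\tp}_{\bl}$ is the $k$th tensor power of the $n$th symmetric power
of the vector representation of $U_q(\gl_{N'})$. Every $\Theta_\gamma$ with
$(\gamma,\xi)>0$ annihilates it. So, by (R1), $B$ acts on it by the braiding of
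$\calC_{N'}$. On this space the operators $q^{2\rho}$ of the two ranks differ by
the factor $x^{k(N-N')}$. The framing corrections of the two ranks also differ by
a power of $x$. After correcting the framing, \eqref{eq.reduction} therefore
expresses a nonzero $\Bbbk(x)$-multiple of $J^{N'}_K$ as an element of
$\calM_N(K)$.
\qed

\subsection{Proof of part (c) of Theorem \ref{thm.3}}

Place decorations $\Gamma_1$ of $K_1$ and $\Gamma_2$ of $K_2$ on the two sides of
the summing sphere. By Schur's lemma,
\[
\dim_q(V_{n\ep_1})\,\bigl\langle(K_1\#K_2)_{(n)}\cup\Gamma_1\cup\Gamma_2\bigr\rangle
=\langle(K_1)_{(n)}\cup\Gamma_1\rangle\,\langle(K_2)_{(n)}\cup\Gamma_2\rangle .
\]
The factor $\dim_qV_{n\ep_1}$ is a Laurent polynomial in $x$.
\qed

\subsection{Proof of part (d) of Theorem \ref{thm.3}}

Let $\BV$ be the exterior of an unknot $A$, and let $P\subset\BV$ be the pattern.
Thus $S$ is the image of $P$ under a longitude-preserving identification of $\BV$
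with a neighborhood of $K$. This identification takes the zero framing of $P$ to
that of $S$. Orient $A$ so that its linking number with $P$ is $\omega$.

Let $e_\nu$ be the zero-framed core of $\BV$ colored by $V_\nu$. Every colored
ribbon graph $G\subset\BV$ can be replaced by a finite sum $\sum_\nu a_\nu e_\nu$.
This means that the two have the same invariant for every embedding of $\BV$, and
in the presence of every graph outside $\BV$. To obtain the sum, cut $G$ along a
meridian disk and decompose the resulting object into simple ones.

We identify $e_\nu$ with the Schur function $s_\nu(y_1,\dots,y_N)$, so that $G$
gives a symmetric Laurent polynomial $z_G(y)=\sum_\nu a_\nu s_\nu(y)$. If $A$ is
colored by $V_\mu$, then (R3) gives
\begin{equation}
\label{eq.hopf}
\langle A_\mu\cup G\rangle=\dim_q(V_\mu)\,z_G(y),\qquad y=q^{2(\mu+\rho)} .
\end{equation}
As $\mu$ varies, these points $y$ are Zariski dense. So $z_G$ is well defined.

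Let $\calS$ be the $\Bbbk(x)$-span of the sequences
$n\mapsto z_{P_{(n)}\cup\Gamma}$, where $\Gamma$ runs over the decorations of $P$
inside $\BV$. By adding curves near $\partial\BV$, we see that $\calS$ is stable
under two operations:
\begin{itemize}
\item[(i)] multiplication by a symmetric Laurent polynomial in $y$, which is
obtained by adding longitudes;
\item[(ii)] the map $s_\nu\mapsto\bigl(\sum_aq^{2(\nu_a+\rho_a)}\bigr)s_\nu$,
which is obtained by adding a meridian colored by $W$.
\end{itemize}

\begin{lemma}
\label{lem.single}
For every $j\in\BZ$, the sequence $n\mapsto s_{(\omega n+j)\ep_1}$ belongs to
$\calS$.
\end{lemma}

\begin{proof}
Apply Alexander's procedure to $A\cup P$, with a meridian of $A$ as the axis. This
presents the link as a closed braid on $k$ strands in which $A$ is a single
strand. Let $v$ be the sum of the signs of the self-crossings of $P$. Apply
Theorem \ref{thm.4} with $\xi=(N-1,\dots,1,0)$, coloring $A$ by $\mu$ and $P$ by
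$n\ep_1$.

The space $V^{\tp}_{\bl}$ is the line spanned by the product of the highest
weight vectors. By (R1),
\[
\tr\bigl(q^{2\rho}B\,\big|\,V^{\tp}_{\bl}\bigr)
=q^{(2\rho,\mu)+(k-1)(N-1)n}\;q^{vn^2+2\omega n\mu_1}.
\]
The decorations $\Gamma_\alpha$ avoid $A$, so we may assume that they lie in
$\BV$. Put $z_\alpha(n)=z_{P_{(n)}\cup\Gamma_\alpha}$. By \eqref{eq.hopf},
\[
\langle\hat\beta_{\bl}\cup\Gamma_\alpha\rangle
=q^{vn^2+v(N-1)n}\dim_q(V_\mu)\,z_\alpha(n)(y),\qquad y=q^{2(\mu+\rho)} .
\]
The factors $q^{vn^2}$ cancel in \eqref{eq.reduction}. Moreover,
$q^{2\omega n\mu_1}=x^{-\omega(N-1)}y_1^{\omega n}$, and Weyl's formula shows
that $q^{-(2\rho,\mu)}\dim_qV_\mu$ is a Laurent polynomial in $y$. After renaming
the coefficients, we get
\begin{equation}
\label{eq.abelian}
\sum_\alpha r_\alpha(x,y)\,z_\alpha(n)(y)=p(x,y)\,y_1^{\omega n},
\end{equation}
where $r_\alpha$ and $p\neq0$ are Laurent polynomials that do not depend on $n$.
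By Zariski density, \eqref{eq.abelian} is an identity in $y$ for each $n$.

Next we symmetrize. Define $s_\nu$ for all $\nu\in\BZ^N$ by the usual quotient of
alternants. The linear map $\pi\colon y^\nu\mapsto s_\nu$ commutes with
multiplication by symmetric Laurent polynomials. Write
$p=\sum_\gamma p_\gamma(x)y^\gamma$, and let $\gamma_0$ be the lexicographically
least exponent with $p_{\gamma_0}\neq0$. Multiply \eqref{eq.abelian} by
$y^{j\ep_1-\gamma_0}$ and apply $\pi$. By (i), the result is an element of
$\calS$, namely
\[
n\longmapsto\sum_\gamma p_\gamma(x)\,s_{m\ep_1+\gamma-\gamma_0},
\qquad m=\omega n+j .
\]

For large $n$, each $s_{m\ep_1+\gamma-\gamma_0}$ is either zero or
$\pm s_{m\ep_1+\gamma'}$, where $m\ep_1+\gamma'$ is dominant and $\gamma'$ does
not depend on $n$. The weight $m\ep_1+\gamma'+\rho$ is obtained by sorting the
entries of $m\ep_1+\gamma-\gamma_0+\rho$ into decreasing order. Hence
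$\gamma'\geq\gamma-\gamma_0\geq0$ lexicographically, and $\gamma'=0$ exactly when
$\gamma=\gamma_0$. So our element is a finite $\Bbbk(x)$-combination of sequences
$s_{m\ep_1+\gamma'}$, in which $s_{m\ep_1}$ has the nonzero coefficient
$p_{\gamma_0}$.

Operation (ii) multiplies $s_{m\ep_1+\gamma'}$ by
\[
q^{2(j+\gamma'_1+\rho_1)}x^{2\omega}+\sum_{a\geq2}q^{2(\gamma'_a+\rho_a)} .
\]
These elements of $\Bbbk(x)$ are distinct for distinct $\gamma'$, since
$\omega\geq1$ and the numbers $\gamma'_a+\rho_a$ are strictly decreasing for
$a\geq2$. By Lagrange interpolation, a polynomial in operation (ii) isolates
$s_{m\ep_1}$.
\end{proof}

To finish, let $\Gamma'$ be a decoration of $K$, and embed $\BV$ as a
neighborhood of $K$ disjoint from $\Gamma'$. By Lemma \ref{lem.single}, there are
$b_\alpha\in\Bbbk(x)$ and decorations $\Gamma_\alpha\subset\BV$ such that, for
large $n$,
\[
\langle K_{(\omega n+j)}\cup\Gamma'\rangle
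=\sum_\alpha b_\alpha(q^n)\,
\langle S_{(n)}\cup\Gamma_\alpha\cup\Gamma'\rangle .
\]
The right hand side lies in $\calM_N(S)$. Finally, the substitution
$n\mapsto\omega n+j$ takes a coefficient $r(x)\in\Bbbk(x)$ to
$r(q^jx^\omega)\in\Bbbk(x)$. This proves part (d).
\qed

\appendix

\section{A free resolution over the monodromy algebra}
\label{sec.app}

In this appendix we prove Proposition \ref{prop.res}, by deforming the
Chevalley--Eilenberg resolution. The relations of Section \ref{sub.pbw} are the
reflection equations \cite{Al,Ma}, and the identity of Section \ref{sub.inv} is
the Cayley--Hamilton identity of \cite{PS}. We include the arguments in the form
that we need.

Let $\calO=\BQ[q]_{(q-1)}$, with uniformizer $\hbar=q^2-1$. Let
$\fg=\gl_N^{\oplus k}$. Let $\fn\subset\fg$ be the sum of the root spaces of
positive $\xi$-degree.

\subsection{A basis of ordered monomials}
\label{sub.pbw}

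Each $V_\lambda$ has a standard $\calO$-lattice, which reduces modulo $\hbar$ to
the irreducible $\gl_N$-module of highest weight $\lambda$ \cite{Lu}. The
braiding preserves these lattices and reduces to the flip. Its square is
congruent to $1+\hbar\sum_{a,b}E_{ab}\otimes E_{ba}$ modulo $\hbar^2$. Hence the
entries of
\[
X_i=(L_i-1)/\hbar
\]
preserve the lattices, and $X_{i,ab}$ reduces to the matrix unit $E_{ba}$ acting
on the $i$th factor. Let $\calB$ be the $\calO$-algebra generated by these
entries. Let $\calB_{\leq d}$ be the span of the monomials of length at most $d$.

Add a second auxiliary strand colored by $W$, and let $\tau$ be the crossing of
the two auxiliary strands. In the braid group,
$\tau L_i\tau L_i=L_i\tau L_i\tau$. Also, for $i<j$ and a suitable sign, $L_i$
commutes with $\tau^{\pm1}L_j\tau^{\mp1}$. In terms of the $X_i$, these relations
read
\[
\tau X_i\tau X_i-X_i\tau X_i\tau=\Bigl[X_i,\frac{\tau^2-1}{\hbar}\Bigr],
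\qquad \bigl[X_i,\ \tau^{\pm1}X_j\tau^{\mp1}\bigr]=0 .
\]
The matrix $\tau$ is congruent to the flip modulo $\hbar$, and $(\tau^2-1)/\hbar$
has entries in $\calO$. So the commutator of any two generators lies in
$\calB_{\leq1}+\hbar\calB_{\leq2}$.

Order the generators so that those of positive $\xi$-degree come last. The
ordered monomials of length $d$ span $\calB_{\leq d}$ modulo
$\calB_{\leq d-1}+\hbar\calB_{\leq d}$. By induction and Nakayama's lemma, the
ordered monomials of length at most $d$ span $\calB_{\leq d}$.

They are also linearly independent. Otherwise, we could scale a relation to be
nonzero modulo $\hbar$ and reduce it. This would contradict the
Poincar\'e--Birkhoff--Witt theorem, because $U(\fg)$ acts faithfully on the sum of
the classical modules $V_{\bl}$. So the ordered monomials are a basis of $\calB$,
and $\calB/\hbar\calB=U(\fg)$ as filtered algebras.

\subsection{The ideal}

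Let $J\subset\calB$ be the span of the ordered monomials that have a factor of
positive $\xi$-degree. We claim that $J$ is the left ideal generated by all the
homogeneous elements of positive $\xi$-degree. It is clearly contained in that
ideal.

Conversely, fix $d$. Take $a\in\calB_{\leq d'}$ and a homogeneous element
$u\in\calB_{\leq d''}$ of $\xi$-degree $l>0$, with $d'+d''\leq d$. We show that
$au\in J$ by downward induction on $l$. For large $l$ we have $u=0$.

We may assume that $u=u'u''$ is an ordered monomial, where $u''$ collects the
factors of positive degree. Then $u''$ has degree at least $l$. Expand $au'$ in
ordered monomials $v'v''$, split in the same way. If $v''=1$, then $v'u''\in J$.
Otherwise $v''u''$ has degree greater than $l$, and $v'(v''u'')\in J$ by
induction. This proves the claim.

Consequently $\calB/J$ is free over $\calO$, with the remaining ordered monomials
as a basis compatible with the filtration. It reduces modulo $\hbar$ to
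$U(\fg)/U(\fg)\fn$.

\subsection{Lifting the Chevalley--Eilenberg resolution}
\label{sub.lift}

The module $U(\fg)/U(\fg)\fn$ has the resolution $U(\fg)\otimes\Lambda^j\fn$.
Filter it by placing $\Lambda^j\fn$ in degree $j$. The associated graded complex
is a Koszul resolution. So the Rees complex is a finite graded free resolution
of the Rees module of $U(\fg)/U(\fg)\fn$.

The Rees algebra of $\calB$ and the Rees module of $\calB/J$ are free of finite
rank over $\calO$ in each degree, and they reduce to their classical
counterparts. We lift the resolution one step at a time, respecting both the Rees
degree and the weights. A surjection from a free module lifts to a surjection, by
Nakayama's lemma in each degree. Its kernel is free over $\calO$ in each degree,
and reduces to the classical kernel. The last kernel has zero reduction, so it is
zero.

Setting the Rees parameter equal to $1$ is exact on graded modules. We obtain a
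finite free resolution $F^\calO_\bullet$ of $\calB/J$, graded by weights, with
$F_0^\calO=\calB$. It reduces to $U(\fg)\otimes\Lambda^\bullet\fn$. In particular,
the basis elements of $F_j^\calO$ have the weights of $\Lambda^j\fn$. These have
positive $\xi$-degree when $j\geq1$.

\subsection{Inverses and the braid action}
\label{sub.inv}

Put $z_a=q^{2(\lambda^i_a+1-a)}$. By (R2), $L_i$ is diagonalizable on
$W\otimes V_{\bl}$, and its eigenvalues are among $z_1,\dots,z_N$. Hence
\begin{equation}
\label{eq.CH}
\prod_{a=1}^N(L_i-z_a)=0 .
\end{equation}
By (R3), a loop colored by $\Lambda^jW$ around the $i$th strand acts by the $j$th
elementary symmetric function of the $z_a$, times a fixed power of $q$. This loop
is a partial quantum trace, over $\Lambda^jW\subset W^{\otimes j}$, of the
monodromy of $j$ parallel strands. That monodromy is a product of copies of $L_i$
and of crossings among the auxiliary strands. So all the coefficients of
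\eqref{eq.CH} belong to $\calB\otimes_\calO\Bbbk$.

The constant term of \eqref{eq.CH} is a nonzero scalar multiple of $Z_i$. It
follows that $\calA$ is the localization of $\calB\otimes_\calO\Bbbk$ at the
central elements $Z_i$, and that the entries of $L_i^{-1}$ lie in $\calA$.

Conjugation by a braid on the $k$ strands takes each $L_i$ to a word in the
$L_j^{\pm1}$; this is the Artin action. It also permutes the $Z_i$. This proves
part (a) of Proposition \ref{prop.res}.

Extension of scalars and central localization are exact, and they take $J$ to
$I$. So $F_\bullet=\calA\otimes_\calB F^\calO_\bullet$ has the properties stated
in part (b).

\subsection{The weights of the cohomology}

Let $V^\calO_{\bl}$ be the lattice in $V_{\bl}$. The complex
$\Hom_\calB(F_\bullet^\calO,V_{\bl}^\calO)$ consists of finite free
$\calO$-modules and is graded by weights. Its generic fiber is
$\Hom_\calA(F_\bullet,V_{\bl})$. Its special fiber is the standard complex for the
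cohomology of $\fn$ with coefficients in the classical module $V_{\bl}$. By upper
semicontinuity, every weight of the generic cohomology is a weight of this Lie
algebra cohomology.

Kostant's theorem \cite{Ko} states that the cohomology of the nilradical of a
parabolic subalgebra, with coefficients in $V_\lambda$, is a sum of irreducible
modules of the Levi subalgebra with highest weights of the form
$w(\lambda+\rho)-\rho$. In our case $\xi$ is central in the Levi subalgebra, so it
acts on such a summand by the scalar $(w(\lambda+\rho)-\rho,\xi)$. The K\"unneth
formula now gives \eqref{eq.kostant}, and proves part (c).
\qed

\end{document}
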